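\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{qst}[thm]{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\pp}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\hA}{\widehat A}
\newcommand{\hB}{\widehat B}
\newcommand{\wt}{\widetilde}
\newcommand{\ud}{^{(d)}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\divis}{div}
\numberwithin{equation}{section}

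\title[The twisted bicanonical map\dots]{The twisted bicanonical map of a variety of maximal Albanese dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth complex projective variety of general type and maximal Albanese dimension. We prove that $|2K_X+\alpha|$ is birational for general $\alpha\in\Pic^0(X)$, and that it is generically finite for every $\alpha$. No assumption is made on $\chi(K_X)$ or on the irregular fibrations of $X$.\par
We also prove that all these systems become birational on the \'etale cover induced by multiplication by $2$ on the Albanese variety. The statements are optimal in every dimension.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a smooth complex projective variety of general type whose Albanese map $a\colon X\to A$ is generically finite. For $\alpha\in\Pic^0(X)$ we denote by $\varphi_\alpha$ the map given by $|2K_X+\alpha|$. We denote by $a_d\colon X\ud\to A$ the base change of $a$ under multiplication by $d$, so that $X\ud$ is a connected \'etale cover of $X$.

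In their study of eventual paracanonical maps, Barja, Pardini and Stoppino show that the twisted bicanonical systems of $X\ud$ are birational for a suitable large $d$, depending on $X$ (\cite[Thm.~4.1]{BPS}). They point out (\cite[Rem.~4.2]{BPS}) that on $X$ itself the $m$-canonical maps are understood for $m\ge 3$, while for $m=2$ only partial results are available. Our main result concerns $X$ itself.

\begin{thm}\label{thm:main}
Let $X$ be a smooth projective variety of general type and maximal Albanese dimension. Then:
\begin{itemize}
\item[(i)] $\varphi_\alpha$ is generically finite for every $\alpha\in\Pic^0(X)$; in particular, the bicanonical map of $X$ is generically finite;
\item[(ii)] $\varphi_\alpha$ is birational for general $\alpha\in\Pic^0(X)$;
\item[(iii)] $|2K_{X\ud}+a_d^*\alpha|$ is birational for every $d\ge2$ and every $\alpha\in\Pic^0(A)$.
\end{itemize}
\end{thm}

One cannot replace $2K_X$ by $K_X$ in (i) or (ii), nor allow $d=1$ in (iii), and the set of $\alpha$ excluded in (ii) can contain a divisor (Example \ref{ex:sharp}).

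Birationality of $|mK_X|$ was proved for $m\ge6$ by Chen and Hacon \cite{CH}, for $m\ge 4$ by Tirabassi \cite{Ti} and for $m\ge3$ by Jiang, Lahoz and Tirabassi \cite{JLT}. Generic finiteness of the bicanonical map of surfaces was settled by Xiao \cite{Xi}. In higher dimension the bicanonical map has been studied by Barja, Lahoz, Naranjo and Pareschi \cite{BLNP}, by Lahoz \cite{La} and by Zhang \cite{Zh}. Their criteria for birationality exclude certain irregular fibrations, and rest on writing bicanonical divisors as sums of two paracanonical divisors.

When $\chi(K_X)=0$, the general system $|2K_X+\alpha|$ may contain no such sum (Example \ref{ex:chi0}). After some preliminaries (\S\ref{sec:prelim}), in \S\ref{sec:split} we find a substitute: there are several decompositions $2K_X=M_i+N_i$ such that \emph{every} twist of $N_i$ is effective, while the $M_i$ move along subtori that generate $\Pic^0(X)$. In \S\ref{sec:general} we deduce (i) and (ii). The point of (ii) is that, if it failed, varying $\alpha$ would produce infinitely many dominant maps from a fixed variety to $X$. Part (iii) is proved in \S\ref{sec:covers}. We do not classify the special pairs $(X,\alpha)$ for which $\varphi_\alpha$ is not birational; \S\ref{sec:examples} contains examples and questions about them.
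\medskip

{\bf Conventions:} Varieties are defined over $\C$ and maps are rational maps. ``Generically finite'' and ``birational'' always mean onto the image. Line bundles on $X$ are written additively.\par
For an abelian variety $B$ we set $\hB:=\Pic^0(B)$, and we use the same letter for an element of $\hB$ and for its pull-backs. In particular $\hA=\Pic^0(X)$. A \emph{quotient} $p\colon A\to B$ is a surjective homomorphism with connected kernel, so that $\hB\subseteq\hA$.\par
A \emph{correspondence} is an irreducible subvariety $W\subset X\times X$, other than the diagonal, that is dominant and generically finite over both factors. A map $\psi$ \emph{identifies} $W$ if $\psi(x)=\psi(y)$ for general $(x,y)\in W$. A generically finite map identifies finitely many correspondences, and it is birational if and only if it identifies none.

\section{Preliminaries}\label{sec:prelim}

From now on $X$ and $a\colon X\to A$ are as in the Introduction. Theorem \ref{thm:main} is birationally invariant, so we may blow up $X$ whenever convenient.

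For a coherent sheaf $\cF$ on an abelian variety $B$, set $V^i(\cF):=\{\beta\in\hB : H^i(\cF\otimes\beta)\neq0\}$. One says that $\cF$ is \emph{M-regular} if $V^i(\cF)$ has codimension $>i$ for all $i>0$. We use the following known results.

\begin{thm}\label{thm:known}\
\begin{itemize}
\item[(a)] {\rm (\cite[Prop.~2.13]{PP})} If $\cF$ is M-regular and $U\subseteq\hB$ is a dense open set, then $\bigoplus_{\beta\in U}H^0(\cF\otimes\beta)\otimes\beta^{-1}\to\cF$ is surjective. In particular, if $\cF\ne0$ then $h^0(\cF\otimes\beta)>0$ for all $\beta$.
\item[(b)] {\rm (\cite[Thm.~1.1]{CJ})} If $f\colon Y\to B$ is a generically finite morphism, with $Y$ smooth and projective, then $f_*\omega_Y$ is a finite direct sum of sheaves $Q^{-1}\otimes p^*\cF$, where $p$ is a quotient of $B$, $\cF$ is M-regular and $Q\in\hB$.
\item[(c)] {\rm (\cite[Thm.~1.2, Cor.~3.2]{Ha})} Suppose that $H^i(\phi^*\cF\otimes H')=0$ for all $i>0$, all isogenies $\phi\colon B'\to B$ and all ample line bundles $H'$ on $B'$. Then $V^i(\cF)\ne\hB$ for $i>0$.
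\item[(d)] {\rm (\cite{KO})} There are only finitely many dominant maps from a given projective variety to a given variety of general type.
\end{itemize}
\end{thm}

The next fact is also well known.

\begin{lem}\label{lem:IT}
Let $f\colon X\to B$ be a morphism to an abelian variety and let $m\ge2$. Then $V^i(f_*\omega_X^m)=\emptyset$ for $i>0$.
\end{lem}
\begin{proof}
Let $Y$ be a minimal model of $X$ (\cite{BCHM}). Since $Y$ is terminal, $f$ induces a morphism $g\colon Y\to B$ and $f_*\omega_X^m=g_*\OO_Y(mK_Y)$. By Kawamata--Viehweg vanishing, $R^ig_*\OO_Y(mK_Y)=0$ and $H^i(mK_Y+\beta)=0$ for all $i>0$ and $\beta\in\hB$.
\end{proof}

We now recall a construction that goes back to \cite{BLNP}. Let $p\colon A\to B$ be a quotient and set $b:=p\circ a$. Let $\cP$ be the normalized Poincar\'e bundle on $B\times\hB$, and for $z\in B$ let $P_z$ be its restriction to $\{z\}\times\hB$. We say that $L\in\Pic(X)$ \emph{moves along $\hB$} if $h^0(L+\beta)>0$ for all $\beta\in\hB$.

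For such an $L$, let $\cL$ be the tensor product of $(b\times1)^*\cP$ with the pull-back of $L$ to $X\times\hB$, and let $\cV:=\pi_*\cL$, where $\pi$ is the projection to $\hB$. The fibre of $\cV$ at a general $\beta$ is $H^0(L+\beta)$. We denote by $\cD^L\subset X\times\hB$ the divisorial part of the zero scheme of $\pi^*\cV\to\cL$. Its restriction to $X\times\{\beta\}$, for $\beta$ general, is the fixed part of $|L+\beta|$. Every component of $\cD^L$ dominates $\hB$: a component $X\times\Gamma$ would give $\cV=\cV(-\Gamma)$, against Nakayama's lemma.

For $x\in X$, trivializing the fibre of $L$ at $x$, we get an evaluation map
$$e^L_x\colon\cV\to P_{b(x)}.$$
We fix a dense open set $X^L\subseteq X$ such that for $x\in X^L$ the map $e^L_x$ is non-zero and the divisorial part of its zero scheme is $D^L_x:=\cD^L|_{\{x\}\times\hB}$.

Suppose that $x,y\in X^L$ and that $e^L_y=\lambda e^L_x$ for a rational section $\lambda$ of $P_{b(y)-b(x)}$. Then
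\begin{equation}\label{eq:lambda}
\divis(\lambda)=D^L_y-D^L_x,\qquad \OO_{\hB}(D^L_y-D^L_x)\cong P_{b(y)-b(x)}.
\end{equation}
In particular, if $D^L_x=D^L_y$, then $b(x)=b(y)$ and $\lambda$ is a constant.

For $\delta\in\hB$, let $\iota_\delta$ be the involution $\beta\mapsto\delta-\beta$ of $\hB$. For $M=N=K_X$, the idea of the next lemma is used in \cite{BLNP} and \cite{Zh}.

\begin{lem}\label{lem:reflection}
Assume that $M$ and $N$ move along $\hB$, and let $x,y\in X^M\cap X^N$ and $\delta\in\hB$. Then $x$ and $y$ are not base points of $|M+N+\delta|$. If they have the same image under the map given by this system, then $e^M_y=\lambda e^M_x$ for a rational section $\lambda$ of $P_{b(y)-b(x)}$, and
\begin{equation}\label{eq:reflection}
D^M_y-D^M_x=\iota_\delta^*(D^N_x-D^N_y).
\end{equation}
In particular, there are divisors $0\le D'\le D^M_x$ and $0\le D''\le D^N_x$ with
\begin{equation}\label{eq:finite}
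P_{b(y)-b(x)}\cong\OO_{\hB}(\iota_\delta^*D''-D').
\end{equation}
\end{lem}
\begin{proof}
By the seesaw principle, $\cP\otimes(1\times\iota_\delta)^*\cP$ is the pull-back of $\delta$ from $B$. This gives multiplication maps
$$H^0(M+\beta)\otimes H^0(N+\delta-\beta)\to H^0(M+N+\delta)$$
depending algebraically on $\beta$. For general $\beta$, evaluation at $x$ and at $y$ is non-zero on both factors, whence the first assertion.

If $x$ and $y$ have the same image, there is a constant $c\ne0$ such that $u(y)=c\,u(x)$ for all $u\in H^0(M+N+\delta)$. So for general $\beta$
$$e^M_y(\beta)\otimes e^N_y(\delta-\beta)=c\;e^M_x(\beta)\otimes e^N_x(\delta-\beta).$$
These are non-zero decomposable tensors. Hence $e^M_y=\lambda e^M_x$ and $e^N_y=\mu e^N_x$, with $\lambda\cdot\iota_\delta^*\mu=c$. Taking divisors and using \eqref{eq:lambda} we get \eqref{eq:reflection}.

The negative part of the divisor in \eqref{eq:reflection} is at most $D^M_x$ and its positive part is at most $\iota_\delta^*D^N_x$. This gives \eqref{eq:finite}.
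\end{proof}

\section{Splitting the bicanonical system}\label{sec:split}

We first need a form of Theorem \ref{thm:known} (b) that is compatible with monodromy. It can be extracted from the theory of Hodge modules on abelian varieties (\cite{PPS}); we give a direct proof.

Let $f\colon X\to A'$ be the composition of $a$ with an isogeny. Let $G$ be the Galois group of the Galois closure of $X\to f(X)$, and let $G_0\subseteq G$ be the subgroup corresponding to $X$. Choose a smooth projective model $\wt X\to X$ of the Galois closure on which $G$ acts, and let $\wt f\colon\wt X\to A'$ be the induced morphism. Then
\begin{equation}\label{eq:isotypic}
\wt f_*\omega_{\wt X}=\bigoplus_V V\otimes\cS(V),\qquad f_*\omega_X=\bigoplus_V V^{G_0}\otimes\cS(V),
\end{equation}
where $V$ runs over the irreducible representations of $G$. The sheaf $\cS(V):=\Hom_G(V,\wt f_*\omega_{\wt X})$ is torsion free of rank $\dim V$ on $f(X)$.

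\begin{prop}\label{prop:isotypic}
For every $V$ there are a quotient $p\colon A'\to B'$, an element $Q\in\widehat{A'}$ and an M-regular sheaf $\cF$ on $B'$ such that $\cS(V)\otimes Q\cong p^*\cF$.

Moreover, let $\Phi$ be a component of a general fibre of $p\circ\wt f$. Then $\Phi$ maps onto a translate of $\ker p$, and the local sections of $V\otimes\cF$ restrict on $\Phi$ to multiples of a single section of $\omega_\Phi\otimes Q$.
\end{prop}
\begin{proof}
By Theorem \ref{thm:known} (b) and the Krull--Schmidt theorem, $\cS(V)$ is a direct sum of non-zero sheaves $Q_j^{-1}\otimes p_j^*\cF_j$, with $p_j\colon A'\to B_j'$ quotients and $\cF_j$ M-regular. Choose an index for which $k:=\dim\ker p_j$ is maximal, and call $p$ and $Q$ the corresponding data. If $k=0$ there is nothing to prove, so assume $k>0$.

Every summand has support $f(X)$, hence $f(X)$ is a union of fibres of $p$. Let $T\subseteq f(X)$ be a general one and set $Y:=\wt f^{-1}(T)$. Then $Y$ is smooth of dimension $k$, its components map onto $T$ and are permuted transitively by $G$, and $(\wt f_*\omega_{\wt X})|_T\cong\wt f_*\omega_Y$ as $G$-sheaves.

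The sheaf $(\cS(V)\otimes Q)|_T$ has a trivial direct summand, so its $H^k$ is non-zero. By Grauert--Riemenschneider vanishing, $V$ occurs in
$$H^k(Y,\omega_Y\otimes Q)=H^0(Y,Q^{-1})^*.$$
Hence $Q$ is trivial on $Y$ and $V$ occurs in $H^0(Y,Q)\cong H^0(Y,Q^{-1})^*$.

Let $\wt X\to Z$ be the Stein factorization of $p\circ\wt f$, and let $G_1\subseteq G$ be the kernel of the action on $Z$. Then $G_1$ is the stabilizer of each component $\Phi$ of $Y$. The lines $H^0(\Phi,Q)$ are fibres of a line bundle on an open subset of the irreducible variety $Z$, so $G_1$ acts on all of them by the same character $\psi$. Thus $H^0(Y,Q)$ is the representation induced by $\psi$, and $G_1$ acts on $V$ through $\psi$. By Frobenius reciprocity, $V$ occurs in $H^0(Y,Q)$ with multiplicity $\dim V$.

Multiplication by the pull-back of a non-zero $k$-form on $T$ gives an equivariant map
$$H^0(Y,Q)\otimes\OO_T\to\wt f_*\omega_Y\otimes Q,$$
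which is a split injection because of the trace. On multiplicity spaces of $V$ it induces a split injection $\OO_T^{\oplus\dim V}\to(\cS(V)\otimes Q)|_T$. The target is torsion free of rank $\dim V$, so this is an isomorphism.

In particular, every $(Q\otimes Q_j^{-1}\otimes p_j^*\cF_j)|_T$ is trivial. By Theorem \ref{thm:known} (a), the line bundle $(Q_j\otimes Q^{-1}\otimes\beta)|_T$ then has a non-zero section for a dense set of $\beta\in\widehat{B'_j}$. So $\ker p\subseteq\ker p_j$, and $Q\otimes Q_j^{-1}$ is a pull-back under $p$. By the maximality of $k$ we get $p_j=p$ for all $j$, which is the first assertion. The second one is given by the isomorphism above.
\end{proof}

\begin{defn}\label{def:vertical}
A \emph{vertical system} is a pair $(M,B)$, where $M\in\Pic(X)$ and $p\colon A\to B$ is a quotient, such that:
\begin{itemize}
\item[(a)] $M$ moves along $\hB$;
\item[(b)] $K_X+Q\sim M+E$ for some $Q\in\hA$ and some effective divisor $E$;
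\item[(c)] every component $\Phi$ of a general fibre of $b=p\circ a$ maps onto a translate of $\ker p$, and $M|_\Phi$ is trivial.
\end{itemize}
\end{defn}

Each $V$ with $V^{G_0}\ne0$ gives a vertical system, as follows. With the notation of Proposition \ref{prop:isotypic}, blow up $X$ so that the image of
$$V^{G_0}\otimes(p\circ f)^*\cF\to\omega_X\otimes Q$$
is a line bundle $M$. Let $A\to B\to B'$ be the factorization of $A\to B'$ into a quotient and an isogeny. Then (a) follows from Theorem \ref{thm:known} (a), (b) holds by construction, and (c) follows from the second part of Proposition \ref{prop:isotypic}. We call these the \emph{vertical systems attached to $f$}.

Let $(M_1,B_1),\dots,(M_s,B_s)$ be the vertical systems attached to $a$, with quotient maps $p_i$, and set $b_i:=p_i\circ a$. The next lemma is a form of a theorem of Chen and Hacon \cite{CH}.

\begin{lem}\label{lem:generate}
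The group $\bigcap_i\ker p_i$ is finite; equivalently, $\sum_i\hB_i=\hA$.
\end{lem}
\begin{proof}
Otherwise $a(X)$ is a union of translates of a non-zero abelian subvariety contained in every $\ker p_i$. Let $T$ be a general such translate and set $Y:=a^{-1}(T)$. By \eqref{eq:isotypic} and Proposition \ref{prop:isotypic}, $a_*\omega_Y$ is a direct sum of numerically trivial line bundles. Since $2c_1(a_*\omega_Y)$ is the push-forward of the ramification divisor, $Y\to T$ has no branch divisor. By purity of the branch locus, the components of $Y$ are birational to abelian varieties. This is impossible, because $X$ is of general type.
\end{proof}

The following is the key step. Its conclusion involves the whole of $\hA$, not only $\hB$.

\begin{thm}\label{thm:split}
If $(M,B)$ is a vertical system, then $2K_X-M$ moves along $\hA$.
\end{thm}
\begin{proof}
Write $K_X+Q\sim M+E$ as in Definition \ref{def:vertical}, and let $H$ be ample on $B$. Since $M$ is trivial on the general fibre of $b$, the divisor $E$ is $b$-big. So $E+kb^*H$ is big for some $k>0$.

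If we blow up $X$, pull back $M$ and add the relative canonical divisor to the pull-back of $E$, the spaces $H^0(2K_X-M+\gamma)$ do not change. So by Kodaira's lemma we may assume that
$$E+kb^*H\sim_{\Q}C+\Gamma,$$
where $C$ is an ample $\Q$-divisor, $\Gamma$ is an effective $\Q$-divisor and $E+\Gamma$ has simple normal crossings support.

For rational $t>0$ set $\Delta_t:=(1-t)E+t\Gamma$. For all small $t$, the divisor $L:=E-\lfloor\Delta_t\rfloor$ is the reduced sum of the prime divisors whose coefficient in $\Gamma$ is smaller than in $E$. Thus $L$ does not depend on $t$, we have $0\le L\le E$, and
\begin{equation}\label{eq:perturb}
L+tk\,b^*H\sim_\Q tC+\{\Delta_t\}.
\end{equation}

Fix $\gamma\in\hA$. By \eqref{eq:perturb} and relative Kawamata--Viehweg vanishing, $R^ib_*\OO_X(K_X+L+\gamma)=0$ for $i>0$. Let $\phi\colon B'\to B$ be an isogeny and let $H'$ be ample on $B'$. Choose $t$ so small that $H'-tk\,\phi^*H$ is ample. Then \eqref{eq:perturb} and Kawamata--Viehweg vanishing on the \'etale cover $X\times_BB'$ give
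$$H^i\bigl(B',\phi^*b_*\OO_X(K_X+L+\gamma)\otimes H'\bigr)=0\quad\text{for } i>0.$$
By Theorem \ref{thm:known} (c) we conclude that
\begin{equation}\label{eq:chi}
h^0(K_X+L+\gamma+\beta)=\chi(K_X+L)\quad\text{for general }\beta\in\hB.
\end{equation}

Take first $\gamma=Q$. Since $K_X+L+Q+\beta\sim (M+\beta)+E+L$ is effective for all $\beta\in\hB$, we get $\chi(K_X+L)>0$. Now \eqref{eq:chi} and semicontinuity give $h^0(K_X+L+\gamma)>0$ for every $\gamma\in\hA$. This proves the theorem, because $K_X+L\le K_X+E\sim 2K_X-M+Q$.
\end{proof}

\section{Generic behaviour of the twisted bicanonical system}\label{sec:general}

We keep the notation of \S\ref{sec:split} and set $N_i:=2K_X-M_i$. For $0\le j\le s$ we set
$$c_j:=(b_1,\dots,b_j)\colon X\to B_1\times\dots\times B_j.$$
The map $c_0$ is constant, and $c_s$ is generically finite by Lemma \ref{lem:generate}.

\begin{proof}[Proof of Theorem \ref{thm:main} (i)]
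Fix $\alpha\in\hA$. By Theorem \ref{thm:split}, both $M_i$ and $N_i+\alpha$ move along $\hB_i$. Let $U\subseteq\bigcap_i(X^{M_i}\cap X^{N_i+\alpha})$ be a dense open set on which $c_s$ has finite fibres. By Lemma \ref{lem:reflection}, $\varphi_\alpha$ is defined on $U$.

Fix $x\in U$. If $y\in U$ and $\varphi_\alpha(y)=\varphi_\alpha(x)$, then \eqref{eq:finite} with $\delta=0$ leaves finitely many possibilities for each $b_i(y)$, hence for $y$.
\end{proof}

Next we show that a \emph{fixed} pair of points is separated by the general twist. This is weaker than (ii), since the pairs identified by $\varphi_\alpha$ could move with $\alpha$. The first half of the proof is close to the regularity statements in \cite{JLT}.

\begin{lem}\label{lem:pair}
There is a dense open set $U\subseteq X$ such that any two distinct points $x,y\in U$ are separated by $|2K_X+\alpha|$ for $\alpha$ in a dense open subset of $\hA$, depending on $x$ and $y$.
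\end{lem}
\begin{proof}
We regard $2K_X$ and the $N_i$ as moving along $\hA$, and $M_i$ as moving along $\hB_i$. Let $U$ be a dense open subset of $X^{2K_X}\cap\bigcap_i(X^{M_i}\cap X^{N_i})$ such that $a$ is finite over a neighbourhood of $a(U)$. By Lemma \ref{lem:IT}, $h^0(2K_X+\alpha)$ is constant. Hence separating two given points is an open condition on $\alpha$, and the zero set of $e^{2K_X}_x$ is
$$Z_x:=\{\alpha\in\hA : x\text{ is a base point of }|2K_X+\alpha|\}.$$

Let $x\in U$. There are dense open sets $U'_i\subseteq\hB_i$ and $U''_i\subseteq\hA$ such that $x$ is not a base point of $|M_i+\beta|$ for $\beta\in U'_i$, nor of $|N_i+\gamma|$ for $\gamma\in U''_i$. So $Z_x$ is disjoint from $U'_i+U''_i$. This set is equal to $\hB_i+U''_i$, because two non-empty open subsets of $\hB_i$ meet. Therefore a prime divisor contained in $Z_x$ is a component of a proper $\hB_i$-invariant closed set, and so it is $\hB_i$-invariant. By Lemma \ref{lem:generate} this cannot hold for all $i$. Hence $D^{2K_X}_x=0$.

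Assume now that $x,y\in U$ are distinct and are not separated for any $\alpha$. Then $e^{2K_X}_y=\lambda e_x^{2K_X}$, and by \eqref{eq:lambda} we have $a(x)=a(y)$ and $\lambda$ is constant. By Lemma \ref{lem:IT} and Theorem \ref{thm:known} (a), the relation $u(y)=\lambda u(x)$ holds for every local section $u$ of $a_*\omega_X^2$ near $a(x)$. This is absurd, since $a$ is finite there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (ii)]
We show by descending induction on $j$ that $(\varphi_\alpha,c_j)$ is birational for general $\alpha$; the case $j=0$ is the statement.

The map $c_s$ identifies finitely many correspondences. By Lemma \ref{lem:pair}, the general $\varphi_\alpha$ identifies none of them. This settles the case $j=s$.
\smallskip

Assume that the claim holds for $j$ and fails for $j-1$. Since $h^0(2K_X+\alpha)$ is constant, the maps $\varphi_\alpha$ form an algebraic family. So there is a dense open set $\Omega\subseteq\hA$ such that, for every $\alpha\in\Omega$, the map $(\varphi_\alpha,c_j)$ is birational and $(\varphi_\alpha,c_{j-1})$ is not. Fix $\alpha\in\Omega$ and write
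$$B:=B_j,\qquad b:=b_j,\qquad M:=M_j,\qquad N:=N_j+\alpha.$$
Both $M$ and $N$ move along $\hB$. We are going to vary the twist only inside $\alpha+\hB$, so that $\cD^M$ and $\cD^N$ stay fixed. The set $\Omega':=\{\delta\in\hB:\alpha+\delta\in\Omega\}$ is open and dense in $\hB$.

Choose a generically finite surjective morphism $\nu\colon X'\to X$, with $X'$ smooth and projective, such that all geometric components of the generic fibres of $\cD^M\to X$ and $\cD^N\to X$ are defined over $\C(X')$. Consider the finite set $\mathcal K$ of pairs $\kappa=(D',D'')$ of effective subdivisors of these two generic fibres such that $D''\neq0$ and $\iota_0^*D''-D'$ is algebraically trivial. Each $\kappa$ can be specialized at a general point $x'\in X'$. It defines a map $u_\kappa\colon X'\dashrightarrow B$ and a homomorphism $h_\kappa\colon\hB\to B$ by the rule
\begin{equation}\label{eq:uh}
\OO_{\hB}(\iota_\delta^*D''_{x'}-D'_{x'})\cong P_{u_\kappa(x')+h_\kappa(\delta)-b(\nu(x'))}.
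\end{equation}
Up to sign, $h_\kappa$ is the homomorphism associated with the class of $D''_{x'}$. Since this divisor is effective and non-zero, $h_\kappa\ne0$. Neither $X'$ nor $\mathcal K$ depends on $\delta$.

Let $\delta\in\Omega'$. The map $(\varphi_{\alpha+\delta},c_{j-1})$ is generically finite by (i), and it is not birational, so it identifies a correspondence $W$. Let $W'\subset X'\times X$ be a component of $(\nu\times1)^{-1}(W)$ dominating $W$. Let $(x',y)\in W'$ be general and set $x:=\nu(x')$.

Since $(\varphi_{\alpha+\delta},c_j)$ is birational, $b(y)\ne b(x)$. Therefore the divisor $D''$ in \eqref{eq:finite} is non-zero: otherwise $D'$ would be effective and algebraically trivial, hence zero, and we would get $b(y)=b(x)$. Comparing \eqref{eq:finite} and \eqref{eq:uh}, and using that $W'$ is irreducible, we find $\kappa\in\mathcal K$ such that $b(y)=u_\kappa(x')+h_\kappa(\delta)$ on $W'$. Thus on $W'$
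$$(\varphi_{\alpha+\delta},c_j)(y)=\bigl(\varphi_{\alpha+\delta}(x),\ c_{j-1}(x),\ u_\kappa(x')+h_\kappa(\delta)\bigr).$$
The right hand side is a function of $x'$, and the left hand side determines $y$. So $W'$ is the graph of a dominant map $\psi_\delta\colon X'\dashrightarrow X$ satisfying
\begin{equation}\label{eq:psi}
b\circ\psi_\delta-u_\kappa=h_\kappa(\delta).
\end{equation}

By Theorem \ref{thm:known} (d), there are finitely many possibilities for the pair $(\psi_\delta,\kappa)$. By \eqref{eq:psi}, the dense set $\Omega'$ is then contained in finitely many fibres of the non-zero homomorphisms $h_\kappa$. This is a contradiction.
\end{proof}

\begin{rem}
The proofs of (i) and (ii) use only two properties of $2K_X$, namely Lemma \ref{lem:IT} for $f=a$ and Theorem \ref{thm:split}. Both hold for $K_X+L$ whenever $L$ is nef and big and moves along $\hA$: the first by Kawamata--Viehweg vanishing, the second because $K_X+L-M\sim E+L-Q$. So $|K_X+L+\alpha|$ is generically finite for every $\alpha$ and birational for general $\alpha$. For instance, $L$ can be the pull-back of any ample line bundle on $A$.
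\end{rem}

\section{Behaviour on the \'etale covers}\label{sec:covers}

To deal with special twists we need two more statements. The first uses the endomorphism attached to a fixed part, as in \cite{BLNP}.

\begin{lem}\label{lem:torsion}
Let $(M,B)$ be a vertical system and let $d\ge2$. For general $x\in X$, the divisor $D^M_x$ contains no non-zero effective divisor that is invariant under translation by $\hB[d]$.
\end{lem}
\begin{proof}
Assume the contrary. Then the translates of $\cD^M$ by $\hB[d]$ have a common component that dominates $X$. Let $\cD'$ be the reduced sum of all such components; it is $\hB[d]$-invariant. The class of $\cD'_\beta:=\cD'|_{X\times\{\beta\}}$ can be written as $F+e(\beta)$, with $F\in\Pic(X)$ and $e\colon\hB\to\hA$ a homomorphism. For general $\beta$, the divisor $\cD'_\beta$ is non-zero and is contained in the fixed part of $|M+\beta|$.

Let $\Phi$ be a component of a general fibre of $b$. For general $\beta$, the line bundle $M+\beta$ is trivial on $\Phi$ and has a section that is not identically zero there. Hence $\cD'_\beta$ does not meet $\Phi$, and so $e(\hB)$ restricts trivially to $\Phi$. Since $\Phi$ maps onto a translate of $\ker p$, we get $e(\hB)\subseteq\hB$. The invariance of $\cD'$ shows that $1-e$ is the identity on $\hB[d]$. Therefore $1-e$ is an isogeny of $\hB$.

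As $F$ is numerically equivalent to a non-zero effective divisor, there is a largest integer $k\ge0$ such that $M-kF$ moves along $\hB$. Let $(\beta,\beta')\in\hB\times\hB$ be general and choose $R\in|M-kF+\beta-ke(\beta')|$. Then $k\cD'_{\beta'}+R$ belongs to $|M+\beta|$, so it contains $\cD'_\beta$. The divisors $\cD'_\beta$ and $\cD'_{\beta'}$ have no common component, because every component of $\cD'$ dominates $X$. Hence $R\ge\cD'_\beta$, and
$$M-(k+1)F+(1-e)(\beta)-ke(\beta')$$
is effective. Since $1-e$ is surjective, by semicontinuity $M-(k+1)F$ moves along $\hB$. This contradicts the choice of $k$.
\end{proof}

Set $A':=A/\bigcap_i\ker p_i$ and let $f\colon X\to A'$ be the induced morphism; $A\to A'$ is an isogeny by Lemma \ref{lem:generate}. Let $\mathcal M$ be the finite set of the vertical systems attached to $a$ or to $f$.

\begin{prop}\label{prop:constant}
Let $W$ be a correspondence. Assume that, for general $(x,y)\in W$ and every $(M,B)\in\mathcal M$, one has $b(x)=b(y)$ and $e^M_y$ is a constant multiple of $e^M_x$. Then the map given by $|mK_X+\alpha|$ does not identify $W$, for any $m\ge2$ and $\alpha\in\hA$.
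\end{prop}
\begin{proof}
Let $(x,y)\in W$ be general. Since $b_i(x)=b_i(y)$ for all $i$, we have $f(x)=f(y)=:z$. We use the notation of \eqref{eq:isotypic}. Choose $\wt x\in\wt X$ over $x$ and $g\in G$ such that $g\wt x$ lies over $y$. Near the fibres over $z$, trivialize the canonical bundles by the pull-back of a local volume form on $f(X)$. Evaluation at $\wt x$ identifies the fibre of $\cS(V)$ at $z$ with $V^*$. An element $v\otimes\ell\in V^{G_0}\otimes V^*$ then takes the value $\ell(v)$ at $x$ and the value $\ell(g^{-1}v)$ at $y$.

Let $V^{G_0}\neq0$. By the assumption on the vertical system given by $V$, and by Theorem \ref{thm:known} (a), these two evaluations are proportional on the whole of $V^{G_0}\otimes V^*$. So $g^{-1}$ acts as a scalar on $V^{G_0}$. It follows that $g^{-1}$ preserves the $G_0$-invariants of every representation of $G$. Applying this to $\C[G/G_0]$ we see that $g$ normalizes $G_0$. Since there are finitely many choices for $g$, the correspondence $W$ is the graph of a birational automorphism $\sigma\ne1$ of $X$, of finite order, with $f\circ\sigma=f$.

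The automorphism $\sigma$ acts on $f_*\omega_X^m$. It permutes non-trivially the general fibre of $f$, so there are at least two non-zero eigensheaves. They are direct summands, hence M-regular by Lemma \ref{lem:IT}. Write $\alpha$ as a pull-back from $A'$. By Theorem \ref{thm:known} (a), $H^0(mK_X+\alpha)$ contains two eigenvectors of $\sigma$ with different eigenvalues. Their ratio is not $\sigma$-invariant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (iii)]
Choose $\alpha'\in\hA$ with $d\alpha'=\alpha$. Then
\begin{equation}\label{eq:eigen}
H^0(X\ud,2K_{X\ud}+a_d^*\alpha)=\bigoplus_{\eta\in\hA[d]}H^0(X,2K_X+\alpha'+\eta).
\end{equation}
This is the decomposition into eigenspaces for the Galois group of $X\ud\to X$, and all summands are non-zero. So it is enough to show that the map $(\varphi_{\alpha'+\eta})_{\eta\in\hA[d]}$ is birational on $X$. It is generically finite by (i); suppose that it identifies a correspondence $W$.

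Let $(M,B)\in\mathcal M$ and set $N:=2K_X-M+\alpha'$, which moves along $\hB$ by Theorem \ref{thm:split}. For general $(x,y)\in W$, Lemma \ref{lem:reflection} gives $e^M_y=\lambda e^M_x$ and
$$D^M_y-D^M_x=\iota_\eta^*(D^N_x-D^N_y)\quad\text{for every }\eta\in\hB[d].$$
Hence $D^M_y-D^M_x$ is $\hB[d]$-invariant. Its negative part is invariant and is contained in $D^M_x$, so it is zero by Lemma \ref{lem:torsion}. As $D^M_y-D^M_x$ is algebraically trivial, we get $D^M_y=D^M_x$. By \eqref{eq:lambda}, $W$ satisfies the assumption of Proposition \ref{prop:constant}. So $\varphi_{\alpha'}$ does not identify $W$, a contradiction.
\end{proof}

\begin{rem}
The same tools give back the tricanonical theorem of \cite{JLT}. For $(M,B)\in\mathcal M$, Theorem \ref{thm:split} allows us to write $3K_X+\alpha=M+N$ with $N=M+N'$ and $N'$ moving along $\hB$. For general $x$, the divisor $D^N_x$ is contained in a general translate of $D^{N'}_x$, so it is zero. By \eqref{eq:reflection}, Proposition \ref{prop:constant} would apply to any correspondence identified by $|3K_X+\alpha|$, so there is none.
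\end{rem}

\section{Examples, remarks and open questions}\label{sec:examples}

\begin{ex}[Optimality]\label{ex:sharp}
Let $A=C\times A_0$, where $C$ is an elliptic curve and $A_0$ is a principally polarized abelian variety of positive dimension, and let $\Theta$ be the product principal polarization. Let $X\to A$ be the double cover given by a smooth divisor in $|2\Theta|$. It is ramified and $h^1(-\Theta)=0$, so it is the Albanese map of $X$.

We have $h^0(K_X+\alpha)=1$ for $\alpha\neq0$, so (i) and (ii) fail for $K_X$. The general fibre of $X\to A_0$ is a curve of genus $2$, so $\varphi_\alpha$ is not birational for $\alpha$ in the divisor $\widehat{A_0}\subset\hA$. In dimension $1$, a curve of genus $2$ shows that $2K_X$ cannot be replaced by $K_X$ and that $\alpha=0$ must be excluded in (ii).
\end{ex}

\begin{ex}[No sums of paracanonical divisors]\label{ex:chi0}
This is a variation on the threefold of Ein and Lazarsfeld \cite{EL}. For each of the seven non-zero elements $g\in\Z_2^3$, take a double cover $C_g\to E_g$ of an elliptic curve by a curve of genus $2$. The group $\Z_2^7$ acts on $\prod C_g$. Let $\Lambda$ be the kernel of the homomorphism $\Z_2^7\to\Z_2^3$ that sends the involution of $C_g$ to $g$, and let $X$ be a resolution of $(\prod C_g)/\Lambda$. Each non-zero element of $\Lambda$ acts non-trivially on at least three factors. So the quotient has canonical singularities and ample canonical class, and $X$ is of general type.

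For the natural map $a\colon X\to A:=\prod E_g$ one has $a_*\omega_X=\bigoplus L_\chi$, where $\chi$ runs over the characters of $\Z_2^3$ and $L_\chi$ is the pull-back of an ample line bundle on $B_\chi:=\prod_{\chi(g)=-1}E_g$. Since $\dim B_\chi=4$ for $\chi\ne1$, we have $q(X)=7$. As $a$ is surjective on fundamental groups, it is the Albanese map.

The system $|K_X+\beta|$ is non-empty only for $\beta\in\bigcup\hB_\chi$. Any two characters have a common non-zero element in their kernels, so $\hB_\chi+\hB_{\chi'}\ne\hA$. Hence for general $\alpha$ the birational system $|2K_X+\alpha|$ contains no sum of two paracanonical divisors.
\end{ex}

\begin{ex}[A bicanonical map that is not Galois]\label{ex:hilb}
Let $S$ be a product of two curves of genus $2$ and let $X$ be its Hilbert square. This is a fourfold of general type and maximal Albanese dimension, and $H^0(2K_X)=\Sym^2H^0(2K_S)$. So $\varphi_0$ is birationally the map $\Sym^2S\to\Sym^2(\pp^1\times\pp^1)$, of degree $16$.

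This map is not Galois, because the exchange of the factors of $S\times S$ does not generate a normal subgroup of $\Z_2^2\wr\Z_2$. Thus the correspondences identified by a bicanonical map need not be graphs. This is why the proof of (ii) passes to a cover $X'$.
\end{ex}

\begin{qst}
Is $\deg\varphi_\alpha\le2^{\dim X}$ for all $X$ and $\alpha$? Equality holds, with $\alpha=0$, for products of curves of genus $2$ and in Example \ref{ex:hilb}.
\end{qst}

\begin{qst}
Assume that $\varphi_\alpha$ is not birational. Does $X$ have a fibration, possibly onto a point, whose general fibre $F$ has positive dimension and $\chi(K_F)=1$? A positive answer would extend to all dimensions the role played by pencils of genus $2$ for the bicanonical map of surfaces.
\end{qst}

\end{document}
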